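# Relaxation to equilibrium with sharp rates for large plane-symmetric solutions of the hard-sphere Boltzmann equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the hard-sphere Boltzmann equation with three-dimensional velocities and data depending on one space variable. The data may be arbitrarily large, discontinuous, and contain vacuum. We prove that solutions are bounded uniformly in time and converge uniformly to the Maxwellian. For periodic data the convergence is exponential. On the whole line, the relative entropy of a localized disturbance of any size is $O(t^{-1/2})$. This rate is exact whenever the disturbance carries nonzero mass, momentum or energy. No a priori bound on the solution is assumed.

## 1. Introduction

Strain [St] proved that small perturbations of a Maxwellian in $\mathbb R^n_x$, $n\ge3$, decay in $L^2$ at the heat-equation rate $t^{-n/4}$. Boltzmann's $H$-theorem suggests that such relaxation should not require smallness. We prove this for plane-symmetric flows of hard spheres:
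$$\mathcal Tf:=\partial_tf+v_1\partial_xf=Q(f,f),\qquad x\in\mathbb R,\ v\in\mathbb R^3. \tag{1.1}$$
Here $Q(f,h)=Q^+(f,h)-\frac12(\nu[f]h+\nu[h]f)$, with
$$Q^+(f,h)=\iint|v-v_*|f(v')h(v_*')\,d\sigma\,dv_*,\qquad \nu[f]=\int|v-v_*|f(v_*)\,dv_*.$$
The measure $d\sigma$ is the uniform probability on $S^2$, and $v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma$.

Put $\|h\|_k=\sup\langle v\rangle^k|h|$. A *solution* is a Borel function $f\ge0$ that satisfies (1.1) in integrated form along every characteristic, with $\|f(t)\|_k$ locally bounded in $t$. For a Maxwellian $M(v)$ let
$$\eta(f)=f\log(f/M)-f+M,\qquad H(t)=\int_\Omega\int\eta(f(t))\,dv\,dx.$$
We consider two settings.

* **(P)** $f_0$ is periodic in $x$ and has positive mass. The set $\Omega$ is a period cell, and $M$ has the same mass, momentum and energy as $f_0$.
* **(L)** $\Omega=\mathbb R$, and $H(0)<\infty$ for some Maxwellian $M$.

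**Theorem 1.** *Let $k>8$, $f_0\ge0$ and $\|f_0\|_k<\infty$, and assume* (P) *or* (L). *Then (1.1) has a unique global solution, and*
$$\sup_{t\ge0}\|f(t)\|_k<\infty,\qquad \lim_{t\to\infty}\|f(t)-M\|_l=0\quad\text{for all }l<k.$$

**Theorem 2.** *In case* (P), *for each $l<k$ there are $C,c>0$ such that $|f(t)-M|\le Ce^{-ct}\langle v\rangle^{-l}$ almost everywhere.*

**Theorem 3.** *In case* (L), *suppose that $\|f_0\|_k<\infty$ for all $k$, and that $\iint\langle x\rangle^\alpha\langle v\rangle^2|f_0-M|<\infty$ for some $\alpha>0$. Then for each $j\ge4$,*
$$H(t)\le C(1+t)^{-1/2},\qquad \|\langle v\rangle^j(f(t)-M)\|_{L^2_{x,v}}\le C_j(1+t)^{-1/4}.$$
*If $\iint(1,v,|v|^2)(f_0-M)\ne0$, the reverse inequalities hold for large $t$, with other positive constants.*

### Previous results and what is new

Rates of relaxation for the inhomogeneous equation were known in two situations.

* *Under a smallness assumption.* This includes data near a Maxwellian [Uk, Ka, St], treated on the line by Liu and Yu [LY]. It also includes data of small relative entropy [DHWY] and nearly homogeneous data [AEP, GMM].
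* *In a bounded or periodic domain, assuming bounds on the solution that are uniform in time.* See Desvillettes and Villani [DV], and later [GMM, IS, HJKLP].

For the large renormalized solutions of [DL], convergence to some Maxwellian is known along subsequences, without a rate [De].

In one space dimension, Cercignani [Ce] used Bony's functional [Bo] to construct large weak solutions. Biryuk, Craig and Panferov [BCP] and Wynter [Wy] obtained large strong solutions for truncated kernels. For true hard spheres, the very recent preprint [U] shows that pointwise bounds propagate on every finite time interval, without smallness.

Thus the absence of finite-time blow-up is not new, although our proof does not use [U]. The new results are the bound uniform in time, the convergence, and the rates. To my knowledge, these are the first relaxation rates for the inhomogeneous hard-sphere equation that assume neither smallness nor an unproved bound.

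Our constants depend on the solution and are not explicit. We do not treat non-cutoff kernels, and on the line we do not obtain a rate in $L^\infty_x$.

### Method

An interaction functional bounds the number of collisions in unit space-time cells. It also yields damping along every characteristic (§3). The collision bound then closes a critical Morrey estimate for the distribution of $v_1$ (§4), and uniform bounds follow (§5).

On the line the nonlinearity is critical for decay, and the mass of the disturbance never becomes small. So Theorem 3 does not follow from Theorem 1 and the small-data theory. We prove it in §8 with a nonlinear energy for the primitives of the five fluid waves.

## 2. The collision operator

Write $v=(v_1,v_\perp)$, $w_l=\langle v\rangle^{-l}$, $m_j=\int\langle v\rangle^jf\,dv$ and $\rho=m_0$.

For every $\xi\in\mathbb R$ and Borel $F\ge0$,
$$\int_{v_1=\xi}\iint|v-v_*|F(v',v_*')\,d\sigma\,dv_*\,dv_\perp=\iint F(v,v_*)\,\mathbf 1_{\{|2\xi-v_1-v_{*1}|\le|v-v_*|\}}\,dv\,dv_*. \tag{2.1}$$
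To see this, write $v_*=v-a\omega$ and $V=v-a\omega/2$, with $\omega$ uniform on $S^2$. Since $\omega_1$ is uniform on $[-1,1]$, the image of $dv_\perp d\omega$ is $a^{-1}\mathbf 1_{|V_1-\xi|\le a/2}\,dV$. The factor $a^{-1}$ cancels the collision kernel.

Carleman's representation [Ca] reads
$$Q^+(f,h)(v)=Q^+(h,f)(v)=\frac1\pi\int\frac{f(p)}{|p-v|}\Big(\int_{v+(p-v)^\perp}h\Big)dp. \tag{2.2}$$

Finally, let $E=|v|^2+|v_*|^2$ and $V=(v+v_*)/2$. Then $|v'|^2,|v_*'|^2=E/2\pm|v-v_*|V\cdot\sigma$, and $|v-v_*||V|\le E/2$. This gives the Povzner inequality
$$\int(|v'|^4+|v_*'|^4)\,d\sigma\le\tfrac23(|v|^2+|v_*|^2)^2. \tag{2.3}$$
If $|v_*|\le|v|$, then $|v-v_*||v|^2|v_*|^2\le2|v|^{11/3}|v_*|^{4/3}$. Hence
$$\int|v|^4Q^+(f,f)\le\tfrac23\int|v|^4\nu[f]f+Cm_{4/3}m_{11/3}. \tag{2.4}$$

**Lemma 2.1.** *Let $l\ge7$, $f\ge0$ and $K_f(v)=\int\langle p\rangle^{5/2}f(p)|p-v|^{-1}dp$. Then:*

(a) $2Q^+(f,w_l)\le w_l\big(\frac9{10}\nu[f]+C\|f\|_{l+1}\big)$.

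(b) $Q^+(f,f)\le\|f\|_lw_l\big(\frac9{10}\nu[f]+C\langle v\rangle^{-1/2}K_f\big)$.

(c) $Q^+(f,f)\le CK_f^{5/4}(\langle v\rangle\|f\|_l)^{3/4}$.

(d) *If $0\le f_n\le Cw_l$ and $f_n\rightharpoonup f$ weak-star, then $Q^+(f_n,f_n)\to Q^+(f,f)$ and $\nu[f_n]\to\nu[f]$ locally uniformly.*

Since $K_f\le C\|f\|_l$, part (b) gives $\|Q(h,h)\|_{l-1}\le C\|h\|_l^2$.

*Proof.* Fix a small $\kappa>0$. Let $B=\{|p|\le\kappa|v|\}$ if $|v|\ge1/\kappa$, and $B=\emptyset$ otherwise.

For $p\in B$, the squared distance from the origin to the plane in (2.2) is at least $|v|^2-|p|^2$. The integral of $w_l$ over that plane is therefore at most $\frac{2\pi}{l-2}(1+O(\kappa))\langle v\rangle^{2-l}$. Also $\langle v\rangle^2\le(1+O(\kappa))|v-p|^2$. Hence
$$2Q^+(f\mathbf 1_B,w_l)\le\tfrac4{l-2}(1+O(\kappa))\,\nu[f]w_l\le\tfrac9{10}\nu[f]w_l.$$

For $p\notin B$ we have $\langle v\rangle\le C\langle p\rangle$. So all plane integrals of $f\mathbf 1_{B^c}$ are at most $C\|f\|_{l+1}\langle v\rangle^{1-l}$. Together with $\int w_l(p)|p-v|^{-1}dp\le C\langle v\rangle^{-1}$, this proves (a).

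One of $|v'|,|v_*'|$ is at least $|v|/2$. Thus $Q^+(f,f)\le2\|f\|_lQ^+(f,w_l\mathbf 1_{|\cdot|\ge|v|/2})$. The last function has plane integrals at most $C\langle v\rangle^{2-l}$. Splitting $f$ over $B$ and $B^c$ proves (b).

In polar coordinates, (2.2) says that $Q^+(f,f)(v)=c\langle\phi,\mathcal R\phi\rangle_{L^2(S^2)}$. Here $\phi(\omega)=\int_0^\infty af(v+a\omega)\,da$, and $\mathcal R$ averages over the great circle $\omega^\perp$. The operator $\mathcal R$ is self-adjoint, and $\mathcal R^2$ has kernel $c|\omega\times\omega'|^{-1}$. So $\mathcal R$ is compact, and
$$\|\mathcal R\phi\|_{L^2}^2\le\|\phi\|_{L^1}\|\mathcal R^2\phi\|_{L^\infty}\le C\|\phi\|_{L^1}^{3/2}\|\phi\|_{L^\infty}^{1/2}.$$
Since $\|\phi\|_{L^1}\le CK_f$ and $\|\phi\|_{L^\infty}\le C\langle v\rangle\|f\|_l$, Cauchy–Schwarz gives (c).

In (d), if $v_n\to v$, the functions $\phi$ associated with $(f_n,v_n)$ are bounded and converge weakly. Compactness of $\mathcal R$ gives the claim for $Q^+$. The claim for $\nu$ is immediate. ∎

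**Lemma 2.2.** (a) *Let $l\ge7$ and $0\le F\le Aw_{l+1}$. Suppose $h$ is bounded in $\|\cdot\|_l$ and solves $\mathcal Th=2Q(F,h)+S$ on $[0,\tau]$, where $|S|\le s(1+\nu[F])w_l$. Then $\sup_t\|h(t)\|_l\le C_{A,\tau}(\|h(0)\|_l+s)$.*

(b) *For $k>8$, (1.1) has a unique solution on a maximal interval $[0,T^*)$. If $\|f(t)\|_k$ is bounded there, then $T^*=\infty$.*

*Proof.* Write $(\mathcal T+\nu[F])h=2Q^+(F,h)-F\nu[h]+S$. Integrate along characteristics, using $\int\nu e^{-\int\nu}\le1$ and Lemma 2.1(a). For $X=\sup_t\|h(t)\|_l$ this gives
$$X\le\|h(0)\|_l+(\tfrac9{10}+CA\tau)X+(1+\tau)s.$$
This proves (a) for small $\tau$, and iteration gives the general case.

For (b), let $A=20\|f_0\|_k$. Define $f\mapsto\tilde f$ by $(\mathcal T+\nu[f])\tilde f=Q^+(f,f)$ and $\tilde f(0)=f_0$. By Lemma 2.1(b), this map preserves $\{0\le f\le Aw_k\}$ for $\tau=c/A$. If two inputs have mean $F$ and difference $h$, then the mean $\tilde F$ and difference $\tilde h$ of the outputs satisfy
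$$(\mathcal T+\nu[F])\tilde h=2Q^+(F,h)-\tilde F\nu[h].$$
The estimate above shows that the map is a contraction in $\|\cdot\|_{k-1}$. Uniqueness follows from (a). ∎

## 3. Entropy, collisions and damping

From now on $\nu=\nu[f]$, $Q=Q(f,f)$ and $Q^+=Q^+(f,f)$. Define functions of $(t,x)$ by
$$\mathcal H=\int\eta(f)\,dv,\qquad\mathcal J=\int v_1\eta(f)\,dv,\qquad d^2=\iiint|v-v_*|\big(\sqrt{f'f_*'}-\sqrt{ff_*}\big)^2d\sigma\,dv\,dv_*.$$
With constants depending on $\|f(t)\|_k$,
$$(\sqrt f-\sqrt M)^2\le\eta(f)\le C\langle v\rangle^2(\sqrt f-\sqrt M)^2,\qquad|\mathcal J|\le C\mathcal H^{1/2}\le C. \tag{3.1}$$
For Lipschitz $\chi(x)\ge0$ of compact support, the $H$-theorem gives
$$\int\chi\mathcal H(t)+\int_s^t\!\!\int\chi d^2\le\int\chi\mathcal H(s)+\int_s^t\!\!\int\chi'\mathcal J. \tag{3.2}$$
To justify this in the presence of vacuum, differentiate $\eta(f_\epsilon)$ along characteristics, where $f_\epsilon=f+\epsilon M$. Replacing $Q$ by $Q(f_\epsilon,f_\epsilon)$ costs $O(\epsilon|\log\epsilon|)$. Then use $(a-b)\log(a/b)\ge4(\sqrt a-\sqrt b)^2$ and Fatou's lemma.

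In case (L), let $\chi\uparrow1$. Boundedness of $\mathcal J$ first shows that $H$ is locally bounded, and then (3.1) shows that the flux term tends to zero. In both settings we obtain $H(t)+\int_s^t\int_\Omega d^2\le H(s)$.

Below, constants may depend on the solution but are uniform on $[0,T^*)$. The letter $J$ denotes an arbitrary unit interval. Young's inequality
$$af\le\eta(f)+(e^a-1)M,\qquad a\in\mathbb R, \tag{3.3}$$
used with $a=c\langle v\rangle^2$ and with large constants $a$, gives
$$\int_Jm_2\,dx\le C,\qquad\iint_Sf\le\varpi\Big(\iint_SM\Big)\quad\text{for }S\subset J\times\mathbb R^3. \tag{3.4}$$
Here $\varpi$ is nondecreasing and $\varpi(0+)=0$. Moreover, $\int_Jd^2dx\le\Delta(t)$ for some $\Delta\in L^1(0,T^*)$.

Let $\Gamma=\iint|v-v_*|ff_*$ be the collision rate. The next lemma uses a localized functional in the spirit of [Bo, Ce].

**Lemma 3.1.** *The quantity $\beta(\tau)=\sup\{\int_s^t\int_J\Gamma:\ 0\le t-s\le\tau,\ |J|=1\}$ is finite and tends to $0$ as $\tau\to0$.*

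*Proof.* Let $\Gamma_1=\iint|v_1-v_{*1}|ff_*$. Multiply the inequality $ff_*\le2f'f_*'+2(\sqrt{f'f'_*}-\sqrt{ff_*})^2$ by $|v-v_*||\sigma_1|=|v_1'-v_{*1}'|$ and integrate. This gives the first bound below, and Cauchy–Schwarz gives the second:
$$\Gamma\le4\Gamma_1+4d^2,\qquad\int|Q|\,dv\le\iiint|v-v_*||f'f_*'-ff_*|\le2\sqrt\Gamma\,d. \tag{3.5}$$

For $0<a\le\frac12$, put $K(z)=\frac12\operatorname{sgn}(z)(1-|z|/a)_+$ and $\chi(x)=e^{-|x-x_0|}$. Define
$$G(t)=\int\chi(x)K(x-y)\operatorname{sgn}(v_1-v_{*1})f(t,x,v)f(t,y,v_*)\,dx\,dy\,dv\,dv_*.$$
By (3.4), $|G|\le C\varpi(Ca)$.

Differentiate $G$ using $K'=\delta_0-\frac1{2a}\mathbf 1_{|z|<a}$. This is justified by mollifying $K$. The Dirac mass contributes $\int\chi\Gamma_1$. By (3.4), the other transport terms are $O(1/a)$, and the collision terms are at most $C\iint\chi|Q|$. Thus
$$\int_s^t\!\!\int\chi\Gamma\le C\varpi(Ca)+C\frac{t-s}a+C\int_s^t\!\!\int\chi(\sqrt\Gamma\,d+d^2).$$
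After absorbing $\sqrt\Gamma$, the last term becomes $C\int_s^t\Delta$. This proves finiteness. For small $\tau$, take $a=\sqrt\tau$. ∎

**Lemma 3.2.** *There are $t_0<T^*$ and $\lambda>0$ such that, for all $x,v$ and $t_0\le s\le t<T^*$,*
$$\int_s^t\nu(\tau,x+(\tau-s)v_1,v)\,d\tau\ge\lambda(1+|v_1|)(t-s)-1.$$

*Proof.* Let $S=\{p:|p|\le R,\ |p_1-v_1|\ge1/R\}$. Let $I_p=[x,x+\Lambda]$ if $p_1<v_1$, and $I_p=[x-\Lambda,x]$ otherwise. We can fix $R$ and $\Lambda$, independently of $s,x,v$, so that
$$\int_S\int_{I_p}f(s,z,p)\,dz\,dp\ge2.$$
In case (P), (3.4) shows that $S$ carries at least half the mass when $R$ is large. We then take for $\Lambda$ a large multiple of the period. In case (L), (3.3) with $a=-1$ bounds the integral below by $\frac\Lambda2\int_SM-H(0)$.

On $S$ we have $1+|v_1|\le(R^2+R+1)|v_1-p_1|$. Put $L=(R^2+R+1)\Lambda$, and suppose $t-s=L/(1+|v_1|)$. Then $z=x+(\tau-s)(v_1-p_1)$ covers $I_p$ as $\tau$ runs over $[s,t]$.

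Use $\nu\ge\int_S|v_1-p_1|f(p)\,dp$, change variables from $\tau$ to $z$, and follow the characteristic of velocity $p$ back to time $s$. By (3.5),
$$\int_s^t\nu\,d\tau\ge2-\int_s^t\int_{|y-x|\le\Lambda+RL}\int|Q|\ \ge\ 2-C\Big(\beta(L)\int_{t_0}^{T^*}\Delta\Big)^{1/2}.$$
This is at least $1$ if $t_0$ is close enough to $T^*$. Summing over consecutive windows proves the lemma with $\lambda=1/L$. ∎

In §§4–6 we translate time so that $t_0=0$. Duhamel's formula then gives
$$f(t,x,v)\le Cw_k(v)+C\int_0^te^{-\lambda(1+|v_1|)r}Q^+(t-r,x-rv_1,v)\,dr. \tag{3.6}$$

## 4. A Morrey estimate, uniform in time

Let $g(t,x,\xi)=\int f(t,x,\xi,v_\perp)\,dv_\perp$.

**Proposition 4.1.** *For all $t<T^*$, all $x$, and all intervals $I$, we have $\int_Ig(t,x,\xi)\,d\xi\le C|I|^{1/4}$.*

*Proof.* Fix $T<T^*$, and let $N=1+\sup_{t\le T,x,I}|I|^{-1/4}\int_Ig$, which is finite. Fix $t\le T$, $x$, and $I$ of length $\epsilon$. Put $a_j=2^j\epsilon$ for $j\in\mathbb Z$.

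By (2.1), $\int Q^+dv_\perp=\sum_jq_j$, where $q_j$ comes from pairs with $a_j/2<|v-v_*|\le a_j$. Such a pair contributes at $\xi$ only if both $v_1$ and $v_{*1}$ are within $a_j$ of $\xi$. Therefore
$$q_j(\xi)\le\Big(\int_{\xi-a_j}^{\xi+a_j}g\Big)^2,\qquad q_j(\xi)\le\frac{2\Gamma}{a_j}. \tag{4.1}$$
By (3.6),
$$\int_Ig\le C\epsilon^{1/4}+C\sum_j\int_0^t\Phi_j\,dr,\qquad\Phi_j(r)=\int_Ie^{-\lambda(1+|\xi|)r}q_j(t-r,x-r\xi,\xi)\,d\xi. \tag{4.2}$$

We bound $\Phi_j$ in three ways. We may estimate both factors of the square in (4.1) using $N$. We may estimate one factor using $N$ and the other by $\rho$. Or we may use $\Gamma$. In the last two cases we substitute $y=x-r\xi$. The result is
$$\Phi_j(r)\le Ce^{-\lambda r}\min\Big\{\epsilon N^2a_j^{1/2},\ \frac{Na_j^{1/4}}r,\ \frac{\gamma(r)}{a_jr}\Big\}, \tag{4.3}$$
where $\gamma(r)=\int e^{-\lambda|y-x|}\Gamma(t-r,y)\,dy$. Extend $\gamma$ and $\Phi_j$ by zero for $r>t$. Lemma 3.1 gives $\int e^{-\lambda r}\gamma\le C$ and $\int_0^\tau\gamma\le C\beta(\tau)$.

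*Large $|j|$.* For any $0<r_1\le r_2$, (4.3) gives
$$\int\Phi_j\le C\Big(\epsilon N^2a_j^{1/2}r_1+Na_j^{1/4}\log\frac{r_2}{r_1}+\frac1{a_jr_2}\Big).$$
For $j\le0$, take $r_1=(N\epsilon a_j^{1/4})^{-1}$ and $r_2=(Na_j^{5/4})^{-1}$. For $j>0$, take $r_1=r_2=(N\epsilon^{1/2}a_j^{3/4})^{-1}$. In both cases
$$\int\Phi_j\le C(1+|j|)2^{-|j|/4}N\epsilon^{1/4}.$$
Fix $j_0$ so that the terms $|j|>j_0$ contribute at most $\frac14N\epsilon^{1/4}$ to (4.2).

*The terms $|j|\le j_0$, for $r\le\tau$.* The first and third bounds in (4.3) give
$$\int_0^\tau\Phi_j\le C\inf_{r_1>0}\Big(\epsilon N^2a_j^{1/2}r_1+\frac{\beta(\tau)}{a_jr_1}\Big)\le C_{j_0}\beta(\tau)^{1/2}N\epsilon^{1/4}.$$
Fix $\tau$ so that these terms contribute at most $\frac14N\epsilon^{1/4}$.

*The terms $|j|\le j_0$, for $r>\tau$.* Suppose first that $\epsilon\le\epsilon_0$. In the second bound of (4.3), only velocities with $v_1$ within $a_{j_0}$ of $I$ are involved. By (3.4), that bound gains a factor $\varpi(C_{j_0}\epsilon_0)$. The contribution is at most $C_{j_0}\tau^{-1}\varpi(C_{j_0}\epsilon_0)N\epsilon^{1/4}$. Fix $\epsilon_0$ so that this is at most $\frac14N\epsilon^{1/4}$.

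If instead $\epsilon>\epsilon_0$, the third bound gives a contribution at most $C_{j_0}/(\epsilon\tau)\le C\epsilon^{1/4}$.

Altogether $N\le C+\frac34N$, with $C$ independent of $T$. ∎

## 5. The uniform pointwise bound

**Lemma 5.1.** *Let $j\in\{2,4\}$. If $\sup_{t,J}\int_Jm_j<\infty$, then $m_s$ is bounded for every $s<\frac{3j}4-\frac19$.*

*Proof.* Proposition 4.1 gives $\rho\le CR^{1/4}+R^{-2}m_2$ for all $R>0$. Hence $\rho\le C(1+m_j)^{1/9}$.

If $\langle v\rangle\ge R$, then one of $\langle v'\rangle,\langle v_*'\rangle$ is at least $R/2$. By (2.1),
$$\int\mathbf 1_{\langle v\rangle\ge R}\,Q^+dv_\perp\le2\rho\int_{\langle v\rangle\ge R/2}f\le C\rho^{5/4}(R^{-j}m_j)^{3/4}\le CR^{-3j/4}(1+m_j)^{8/9}.$$
By Hölder's inequality and the hypothesis,
$$\int_{|\xi|\le2R}e^{-\lambda|\xi|r}(1+m_j)^{8/9}(t-r,x-r\xi)\,d\xi\le CR^{1/9}r^{-8/9}.$$
So (3.6) gives $\int_{R\le\langle v\rangle<2R}f\,dv\le CR^{3-k}+CR^{1/9-3j/4}$. Multiply by $R^s$ and sum over dyadic $R\ge1$. ∎

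By (3.4), it follows that $m_{4/3}$ is bounded.

**Lemma 5.2.** $\sup_{t,J}\int_Jm_4<\infty$.

*Proof.* Fix $(t,x)$ and $0<\kappa\le\lambda/2$, and let $\psi(s,y)=e^{-\kappa(t-s)-\kappa|y-x|}$. Let $X,Y,Z$ be the integrals of $(1+|v_1|)f$, $Q^+$ and $\nu f$, respectively, against $\psi|v|^4$ over $[0,t]\times\mathbb R\times\mathbb R^3$. They are finite because $k>8$. The equation gives
$$\iint\psi(t)|v|^4f(t)+Z\le C_\kappa+Y+\kappa X.$$
By (2.4), the bound on $m_{4/3}$, and $C\langle v\rangle^{11/3}\le\kappa|v|^4+C_\kappa$,
$$Y\le\tfrac23Z+\kappa X+C_\kappa.$$
Finally, $\psi(s,y)\le e^{\kappa(1+|v_1|)r}\psi(s-r,y-rv_1)$. So (3.6) gives $X\le C_\kappa+C_1Y$, with $C_1$ independent of $\kappa$.

Combining these, $Y\le(\frac23+\frac53\kappa C_1)Y+C_\kappa$. For small $\kappa$, this bounds $Y$, then $X$, and then $\iint\psi(t)|v|^4f(t)$. ∎

By Lemma 5.1, $m_{5/2}$ is bounded. Since $\langle v\rangle\le\langle v'\rangle\langle v_*'\rangle$, (2.1) gives $\int\langle v\rangle^{5/2}Q^+dv_\perp\le m_{5/2}^2$. Then (3.6) gives
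$$\int\langle v\rangle^{5/2}f\,dv_\perp\le C. \tag{5.1}$$

Fix $T<T^*$, and let $A=3+\sup_{t\le T}\|f(t)\|_k$. We claim that $K_f\le C\log A$. The region $|p-v|>1$ contributes at most $m_{5/2}$. In the unit ball around $v$, the region $|p_1-v_1|>1/A$ contributes at most $C\log A$, by (5.1). The rest contributes at most $C$, because $\langle p\rangle^{5/2}f\le A$.

Let $\vartheta=1/(8k+8)$. Use Lemma 2.1(c) for $\langle v\rangle\le A^\vartheta$, and Lemma 2.1(b) otherwise. This gives
$$Q^+\le w_k\big(\tfrac9{10}A\nu+CA^{1-\vartheta/4}\big).$$
Integrate along characteristics. Use $\int\nu e^{-\int\nu}\le1$ for the first term and Lemma 3.2 for the second:
$$A\le C+\tfrac9{10}A+CA^{1-\vartheta/4}.$$
Thus $A$ is bounded independently of $T$. By Lemma 2.2, $T^*=\infty$ and $\sup_t\|f(t)\|_k<\infty$.

## 6. Convergence: end of the proof of Theorem 1

Take any $t_n\to\infty$ and $x_n\in\mathbb R$. Put $f_n(t,x,v)=f(t_n+t,x_n+x,v)$, and use the subscript $n$ for the same translation of other functions.

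Along a subsequence, $f_n\rightharpoonup f_\infty$ weak-star. Both $f_n$ and $\mathcal Tf_n$ are bounded, so velocity averages of $f_n$ are precompact in $L^2_{\rm loc}$ [GLPS]. After a further extraction, for almost every $(t,x)$,
$$f_n(t,x,\cdot)\rightharpoonup f_\infty(t,x,\cdot),\qquad d_n(t,x)\to0.$$
By (3.5), $f_\infty'f_{\infty*}'=f_\infty f_{\infty*}$. So $f_\infty(t,x,\cdot)$ is a Maxwellian or zero [CIP]. Also $\mathcal Tf_\infty=0$, so $f_\infty=\Phi(x-tv_1,v)$ with $\Phi$ bounded.

For a Maxwellian the collision identity holds for every $\sigma$. Choose $\sigma=e_2$, so that $v_1'=v_{*1}'=(v_1+v_{*1})/2$. For almost every $(v,v_*)$ we obtain
$$\Phi(p,v)\Phi(q,v_*)=\Phi(\tfrac{p+q}2,v')\,\Phi(\tfrac{p+q}2,v_*')\quad\text{for a.e. }(p,q).$$
The left side is thus annihilated by $\partial_p-\partial_q$. Unless $\Phi\equiv0$, testing in $q$ gives $\partial_p\Phi(\cdot,v)=c(v)\Phi(\cdot,v)$. Boundedness forces $\Phi(\cdot,v)$ to be constant. Hence $f_\infty$ does not depend on $(t,x)$.

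In case (P), the conservation laws give $f_\infty=M$. In case (L), the same follows from $\iint|f-M|^2\le CH(0)$.

Now write $(\mathcal T+\nu)(f-M)=Q^+-\nu M$, and set $\omega(t,x)=\sup_v\langle v\rangle^4|Q^+-\nu M|$. We have $|Q^+-\nu M|\le Cw_{k-1}$. So $\omega$ is bounded, and Lemma 2.1(d) gives $\omega_n\to0$ almost everywhere. By Lemma 3.2 and dominated convergence,
$$\int|f-M|(t_n,x_n,v)\,dv\le Ce^{-\lambda t_n}+C\int_0^{t_n}\!\!\int e^{-\lambda r}\langle\xi\rangle^{-2}\omega_n(-r,-r\xi)\,d\xi\,dr\to0.$$
The sequences were arbitrary, so $\sup_x\int|f-M|\,dv\to0$. Lemma 2.1(d) now gives $\sup_x\omega(t,x)\to0$, and Duhamel's formula gives $\|f(t)-M\|_4\to0$. Interpolation completes the proof. ∎

## 7. Proof of Theorem 2

In this section suprema are essential; Lemma 2.2(a) is unaffected. Let $l=k-1>7$.

We use the linear theorem of Gualdani, Mischler and Mouhot [GMM, §4]. It says that the semigroup $S(t)$ of the periodic problem $\mathcal Th=2Q(M,h)$ satisfies
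$$\|S(t)h\|_l\le Ce^{-ct}\|h\|_l$$
whenever $h$ has zero total mass, momentum and energy. Their normalization of the period and of $M$ affects only the constants.

Fix $\tau$ with $Ce^{-c\tau}\le\frac14$, and let $h=f-M$. Lemma 2.2(a) with $F=(f+M)/2$ gives $\|h(t+s)\|_l\le C\|h(t)\|_l$ for $0\le s\le\tau$.

The difference $h(t+s)-S(s)h(t)$ solves the linearized equation with zero data and source $Q(h,h)$. This source is at most $C\|h(t)\|_l^2\,\nu[M]w_l$ in absolute value. A second application of Lemma 2.2(a) gives
$$\|h(t+\tau)\|_l\le\tfrac14\|h(t)\|_l+C\|h(t)\|_l^2.$$
By Theorem 1, the right side is at most $\frac12\|h(t)\|_l$ for large $t$. Interpolation gives the other weights. ∎

## 8. Proof of Theorem 3

By Galilean invariance and the scaling $f\mapsto ab^4f(at,abx,bv)$, we may take $M=(2\pi)^{-3/2}e^{-|v|^2/2}$. Let $h=f-M$. In this section $\|\cdot\|$ and $\|\cdot\|_\infty$ are the $L^2_x$ and $L^\infty_x$ norms.

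By Theorem 1, every moment of $h$ with a polynomially bounded weight tends to zero uniformly in $x$. By (3.1) and Cauchy–Schwarz, its $L^2_x$ norm is at most $CH(t)^{1/2}$. Likewise $\|\langle v\rangle^jh\|_{L^2_{x,v}}^2\le C_jH(t)$.

### 8.1. Moment equations

Let $(\varphi,\psi)=\int\varphi\psi M$ and $L\varphi=-2M^{-1}Q(M,M\varphi)$. We use two classical facts of Hilbert and Grad [CIP, Ch. 7].

* $L$ is self-adjoint and nonnegative on $L^2(M)$. Its kernel consists of the collision invariants, and it has a spectral gap.
* Its gain part $P\varphi=\iint|v-v_*|M_*(\varphi'+\varphi_*')\,d\sigma\,dv_*$ is compact on $L^2(M)$ and maps this space into locally bounded functions.

An orthonormal basis of $\ker L$ is
$$\psi_\pm=\tfrac1{\sqrt2}\Big(\tfrac{|v|^2}{\sqrt{15}}\pm v_1\Big),\qquad\psi_1=\tfrac{|v|^2-5}{\sqrt{10}},\qquad\psi_2=v_2,\qquad\psi_3=v_3.$$
It satisfies $(v_1\psi_i,\psi_j)=\lambda_i\delta_{ij}$, where $\lambda_\pm=\pm\sqrt{5/3}$ and $\lambda_1=\lambda_2=\lambda_3=0$. Thus $\varphi_i=(v_1-\lambda_i)\psi_i$ is orthogonal to $\ker L$. Let $\hat\varphi_i=L^{-1}\varphi_i\in(\ker L)^\perp$.

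We have $|\hat\varphi_i|\le C\langle v\rangle^4$. Indeed, $\nu[M]\hat\varphi_i=P\hat\varphi_i+O(\langle v\rangle^3)$, so $\hat\varphi_i$ is locally bounded. For large $R$, the positive operator $\mathbf 1_{|v|>R}\,\nu[M]^{-1}P\,\mathbf 1_{|v|>R}$ is a strict contraction on $L^2(M)$. By (2.3), it maps $|v|^4$ below $\frac34|v|^4$. The Neumann series gives the bound.

Put $\mu_{ij}=(\hat\varphi_i,\varphi_j)$, $\mu_i=\mu_{ii}>0$ and $\mu=\min_i\mu_i$. By parity, $\mu_{ij}=0$ for distinct $i,j\in\{1,2,3\}$. Therefore
$$\chi_i=\hat\varphi_i+\sum_{j:\lambda_j\ne\lambda_i}\frac{\mu_{ij}}{\lambda_i-\lambda_j}\psi_j$$
satisfies $L\chi_i=\varphi_i$ and $((v_1-\lambda_i)\chi_i,\psi_j)=\mu_i\delta_{ij}$.

Let $u_i,r_i,z_i,y_i$ be the moments of $h$ against $\psi_i$, $\varphi_i$, $\chi_i$ and $(v_1-\lambda_i)\chi_i$, respectively. With $D_i=\partial_t+\lambda_i\partial_x$,
$$D_iu_i+\partial_xr_i=0,\qquad D_iz_i+\partial_xy_i=s_i:=\int\chi_iQ\,dv. \tag{8.1}$$
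For large $t$, let $M_u$ be the Maxwellian with the same mass, momentum and energy as $f(t,x,\cdot)$.

**Lemma 8.1.** *For large $t$, we have $\|\sqrt f-\sqrt{M_u}\|_{L^2_v}\le Cd$ at every $x$, and*
$$H(t)\le C\big(\|u\|^2+t^{1/4}\|d\|^2+t^{-1}\big). \tag{8.2}$$

*Proof.* Let $\gamma=\sqrt f-\sqrt{M_u}$. Then $\|\langle v\rangle^2\gamma\|_{L^2_v}\to0$ uniformly in $x$. Expand $\sqrt{f'f_*'}-\sqrt{ff_*}$ in $\gamma$, and take the $L^2$ norm that defines $d$.

By the spectral gap, the linear part has norm at least $c\|\gamma-\Pi\gamma\|_{L^2_v}$, where $\Pi$ projects onto the span of the $\psi_i\sqrt{M_u}$. The quadratic part has norm $o(1)\|\gamma\|_{L^2_v}$. Since $\int\psi_i(2\sqrt{M_u}\gamma+\gamma^2)=0$, also $\|\Pi\gamma\|_{L^2_v}=o(1)\|\gamma\|_{L^2_v}$. This proves the first claim.

Use (3.1) and split velocities at $\langle v\rangle=t^{1/8}$. For every $j$,
$$\mathcal H\le C|u|^2+C\int\langle v\rangle^2\gamma^2\le C|u|^2+Ct^{1/4}d^2+C_jt^{-j}.$$
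On the other hand, (3.1), (3.2) and the hypothesis on $f_0$ give
$$\int_{|x|\ge2X}\mathcal H(t)\le CX^{-\alpha}+CtX^{-1/2}.$$
Take $X=t^{\max(4,1/\alpha)}$, and then take $j$ large. ∎

By Cauchy–Schwarz, $\int\langle v\rangle^j|f-M_u|\le C_jd$ for every $j$. So for polynomially bounded $\varphi$,
$$\int\varphi h=F_\varphi(u)+O(d),\qquad F_\varphi(u):=\int\varphi(M_u-M)=\sum_j(\varphi,\psi_j)u_j+O(|u|^2), \tag{8.3}$$
and $F_\varphi$ is smooth near $0$. Put $N_i=F_{\varphi_i}$, so that $N_i(u)=O(|u|^2)$.

We have $Q=2Q(M,f-M_u)+Q(f+M_u-2M,f-M_u)$ and $L\chi_i=\varphi_i$. Hence
$$s_i=N_i(u)-r_i+O\big((|u|+d)d\big). \tag{8.4}$$
In particular $s_i=O(d)$.

Let $\theta(x)=\frac12e^{-|x|}$ and $U=\theta*u$. Define
$$\delta(t,x)^2=\int\theta(x-x')\big(|u(t,x')-U(t,x)|^2+d(t,x')^2\big)dx',\qquad\mathcal D(t)=\|\delta\|^2.$$
The function $\delta$ is bounded, and $\mathcal D=\|u\|^2-\|U\|^2+\|d\|^2$.

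**Lemma 8.2.** $\int_0^\infty\mathcal D\,dt<\infty$.

*Proof.* We use a compensating functional, as in [Ka, St]. Let
$$[a,b]=\int a(b-\theta*b)=-\int a\,\partial_x^2(\theta*b).$$
Then $[a]^2:=[a,a]=\frac12\iint\theta(x-x')|a(x)-a(x')|^2$. So $[F(u)]\le\operatorname{Lip}(F)[u]$. By Plancherel, $[a]\le\|a\|$, $\|\partial_xU\|\le[u]$ and $\|u\|^2-\|U\|^2\le2[u]^2$.

Since $\|u\|_\infty\to0$, (8.3) gives
$$[r_i]+[y_i-\mu_iu_i]\le o(1)[u]+C\|d\|,\qquad[z_i]\le C[u]+C\|d\|.$$
The functional $I=\sum_i\int z_i\partial_xU_i$ is bounded. By (8.1), for large $t$,
$$I'=\sum_i\Big(-[y_i,u_i]+[z_i,r_i]+\int s_i\partial_xU_i\Big)\le-\tfrac\mu2[u]^2+C\|d\|^2.$$
Integrate in time and use $\int_0^\infty\|d\|^2\le H(0)$. ∎

Note that $|\theta'|=\theta$. For each moment $a=F(u)+O(d)$ as in (8.3), Taylor's formula gives the pointwise bounds
$$\theta*a=F(U)+O(\delta),\qquad\partial_x(\theta*a)=O(\delta),\qquad\theta*F(u)=F(U)+O(\delta^2). \tag{8.5}$$
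In particular,
$$\|U\|_\infty^4\le C\|U\|^2\|\partial_xU\|^2\le C\mathcal D. \tag{8.6}$$

### 8.2. Primitives

Fix a large final time $T$. All constants below are independent of $T$. Let $\ell=\sqrt T$, $\theta_\ell=\ell^{-1}\theta(\cdot/\ell)$ and $K_\ell(x)=\frac12\operatorname{sgn}(x)e^{-|x|/\ell}$. Then $K_\ell'=\delta_0-\theta_\ell$. Define
$$\bar u_i=(\theta_\ell*U_i(0))(x-\lambda_it),$$
$$V_i=(K_\ell*U_i(0))(x-\lambda_it)-\int_0^t(\theta*r_i)(s,x-\lambda_i(t-s))\,ds,$$
and put $W_i=V_i-\theta*z_i$ and $Y_i=\theta*y_i$.

By (8.1), $\partial_xV=U-\bar u$. Also $\|V-W\|\le C$. Since $u(0)\in L^1$, for each fixed $t_1$ we have
$$\|\bar u\|_\infty^2\le\frac CT,\qquad\|\bar u\|^2\le\frac C{\sqrt T},\qquad\|W(t_1)\|_\infty\le C,\qquad\|W(t_1)\|^2\le C\sqrt T. \tag{8.7}$$
For large $t$, (8.1) and (8.3)–(8.5) give
$$D_iW_i=\partial_xY_i-N_i(U)+O(|U|\delta+\delta^2), \tag{8.8}$$
$$\partial_xW_i=U_i-\bar u_i+O(\delta),\qquad Y_i=\mu_iU_i+O(|U|^2+\delta). \tag{8.9}$$
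Consequently
$$|\partial_xW|\le C,\qquad Y_i\,\partial_xW_i\ge\tfrac\mu2U_i^2-C(|U|^4+\delta^2+|\bar u|^2). \tag{8.10}$$
The functions $U,W,Y$ and their first derivatives are bounded in $L^2_x\cap L^\infty_x$, locally in time. This justifies the computations below.

We also need a primitive of the fluid entropy. The Euler entropy and its flux are
$$S(u)=\int\eta(M_u)=\tfrac12|u|^2+O(|u|^3),\qquad q(u)=\int v_1\eta(M_u)=\tfrac12\sum_j\lambda_ju_j^2+O(|u|^3).$$
They satisfy $\nabla q=\nabla S\,\nabla F$, where $F=(F_{v_1\psi_j})_j$ is the Euler flux. By (8.5), $\partial_tU+\partial_x(F(U)+B)=0$ with $B=O(\delta)$. Hence
$$\partial_tS(U)+\partial_x\big(q(U)+\nabla S(U)\cdot B\big)=O(\delta^2).$$
So $E(t,x)=\int_{-\infty}^xS(U)$ satisfies
$$0\le E\le CH(t),\qquad\partial_xE=S(U),\qquad\partial_tE=-q(U)+O(|U|\delta+\mathcal D). \tag{8.11}$$

### 8.3. The nonlinear energy

**Proposition 8.3.** *There are $t_1,C,\Theta$, independent of $T$, and a functional $\mathcal F\ge C^{-1}\|W\|^2$ with $\mathcal F(t_1)\le C\sqrt T$, such that on $[t_1,T]$*
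$$\mathcal F'\le\Theta\|U\|^2+C(\mathcal D+T^{-1})(\mathcal F+\sqrt T). \tag{8.12}$$
*If $H(t)\to0$, one can take $\Theta=-\mu/40$.*

*Proof.* We take $\mathcal F=\sum_i\mathcal F_i$, and write $\mathcal E$ for any quantity bounded by the last term of (8.12). The time $t_1$ is chosen last, so that $\|U\|_\infty$ is as small as needed.

**Sound waves, $i=\pm$.** An exponential of $W_i$ controls the self-interaction of the wave, as in the Hopf–Cole transformation. A monotone weight, in the spirit of [Go, Al], controls its interaction with the other waves. Put
$$\omega=e^{\mp KE},\qquad G=\cosh(\kappa W_i),\qquad\mathcal F_i=\kappa^{-2}\int\omega(G-1).$$
We have $|\lambda_i-\lambda_j|\ge1$ for $j\ne i$, and $\lambda_i$ is an extreme speed. So (8.11) gives
$$D_i\omega\le K\omega\Big(-\tfrac12\sum_{j\ne i}U_j^2+C(|U|^3+|U|\delta+\mathcal D)\Big),\qquad|\partial_x\omega|\le CK\omega|U|^2.$$
By (8.8) and an integration by parts,
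$$\mathcal F_i'\le\kappa^{-2}\!\int(G-1)D_i\omega-\int\omega G\,Y_i\partial_xW_i+\kappa^{-1}\!\int G\big(|Y_i\partial_x\omega|+C\omega(|U|^2+\delta^2)\big).$$
Apply (8.10). For large $t_1$, depending on $\kappa$ and $K$, all terms of degree at least three in $U$ are bounded by $\kappa^{-1}\omega G|U|^2$. Apply Young's inequality to the terms containing $|U|\delta$. We obtain, with $C_0$ independent of $\kappa$ and $K$,
$$\mathcal F_i'\le\int\omega\Big[-\frac K{2\kappa^2}(G-1)\sum_{j\ne i}U_j^2-\frac\mu2GU_i^2+\frac{C_0}\kappa G|U|^2\Big]+C\int G(\delta^2+|\bar u|^2)+C\mathcal D\mathcal F_i.$$
Since $W_i$ is uniformly Lipschitz in $x$, we have $\|G\|_\infty\le C(1+\mathcal F_i)$. By (8.7), $\int G|\bar u|^2\le CT^{-1/2}+C\mathcal F_i/T$. So the last two terms are of type $\mathcal E$.

Choose $\kappa=100C_0/\mu$ and $K=2C_0\kappa$. Then
$$\mathcal F_i'\le\int\omega\Big(-\frac\mu4U_i^2+\frac\mu{100}|U|^2\Big)+\mathcal E. \tag{8.13}$$

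**Stationary waves, $i=1,2,3$.** Let $m=\int v_1h$ and $p=\frac13\int|v|^2h$, viewed as linear functions of $u$. Then $q=pm+O(|u|^3)$.

If $M_u$ has velocity $w$ and temperature $\vartheta$, then $\sqrt{10}N_1=m(|w|^2+5(\vartheta-1))$, and $N_i=mw_i$ for $i=2,3$. Also $5(\vartheta-1)=2p+\sqrt{10}u_1+O(|u|^2)$. Thus
$$N_i(u)=mu_i+b_iq(u)+O(|u|^3),\qquad b_1=2/\sqrt{10},\quad b_2=b_3=0.$$

From now on evaluate $m$ and $q$ at $U$, and let $\varrho=\theta*\rho$. Then $\partial_t\varrho+\partial_xm=0$, $\varrho=1+O(|U|)$ and $\partial_x\varrho=O(\delta)$. Put $R=|U|(|U|^2+\delta+|\bar u|)+\delta^2$. By (8.8), (8.9) and (8.11),
$$(\varrho\partial_t+m\partial_x)W_i=\partial_x(\varrho Y_i)-b_iq+O(R),\qquad(\varrho\partial_t+m\partial_x)E=-q+O(R+\mathcal D).$$

Choose $\varepsilon>0$ with $\varepsilon\ge2\sup_{t\ge t_1,x}E$, and define
$$\Psi(W,E)=\tfrac12W^2-b_iE\big(W-\varepsilon\sin(W/\varepsilon)\big),\qquad\mathcal F_i=\int\varrho\,\Psi(W_i,E).$$
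Direct differentiation gives
$$\tfrac12\le\Psi_{WW}\le\tfrac32,\qquad\tfrac14W^2\le\Psi\le\tfrac34W^2,\qquad|\Psi_{WE}|\le2,$$
$$|\Psi_W|+|\Psi_E|\le4|W|,\qquad|\Psi_E|\le W^2/\varepsilon,\qquad|b_i\Psi_W+\Psi_E|\le2\varepsilon.$$
The last bound expresses the cancellation between the two occurrences of $q$. It follows that
$$\mathcal F_i'\le-\int\varrho Y_i\big(\Psi_{WW}\partial_xW_i+\Psi_{WE}S(U)\big)+2\varepsilon\int|q|+C\int|W_i|R+C\varepsilon^{-1}\mathcal D\mathcal F_i.$$
By (8.10), the first term is at most $-\frac\mu8\|U_i\|^2+\frac\mu{200}\|U\|^2+\mathcal E$ for large $t_1$. By Young's inequality,
$$C\int|W_i|R\le\tfrac\mu{200}\|U\|^2+C\int W_i^2(|U|^4+\delta^2+|\bar u|^2)+C\mathcal D.$$
The last two terms are of type $\mathcal E$, by (8.6), (8.7) and $\|W_i\|_\infty^2\le C(1+\mathcal F_i)$. So, with $C_2$ independent of $\varepsilon$,
$$\mathcal F_i'\le-\tfrac\mu8\|U_i\|^2+\big(\tfrac\mu{100}+C_2\varepsilon\big)\|U\|^2+\mathcal E. \tag{8.14}$$

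Summing (8.13) and (8.14) gives (8.12). The lower bound on $\mathcal F$ is clear, and the bound on $\mathcal F(t_1)$ follows from (8.7).

If $H(t)\to0$, then $E\to0$ uniformly. For large $t_1$ we then have $\frac12\le\omega\le2$, and $\varepsilon=\mu/(100C_2)$ is admissible. Each of the five inequalities becomes
$$\mathcal F_i'\le-\tfrac\mu8\|U_i\|^2+\tfrac\mu{50}\|U\|^2+\mathcal E.$$
Their sum gives $\Theta=-\mu/40$. ∎

### 8.4. Conclusion

*The entropy tends to zero.* The norm $\|U\|$ is bounded and $\mathcal D\in L^1$. So (8.12) and Gronwall's lemma give $\|V(T)\|^2\le CT$. At time $T$,
$$\|U\|^2=\int U\cdot(\partial_xV+\bar u)\le\|\partial_xU\|\|V\|+C\|\bar u\|\le C(T\mathcal D(T))^{1/2}+CT^{-1/4}.$$
Since $\mathcal D\in L^1$, there are $T_n\to\infty$ with $T_n\mathcal D(T_n)\to0$. By (8.2),
$$H(t)\le C\big(\|U\|^2+t^{1/4}\mathcal D+t^{-1}\big). \tag{8.15}$$
Thus $H(T_n)\to0$. As $H$ is nonincreasing, $H(t)\to0$.

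*Upper bound.* We may now apply (8.12) with $\Theta=-\mu/40$. Gronwall's lemma gives
$$\|V(T)\|^2+\int_{t_1}^T\|U\|^2dt\le C\sqrt T. \tag{8.16}$$
By monotonicity and (8.15), $(T-t_1)H(T)\le\int_{t_1}^TH\le C\sqrt T$. This proves both upper bounds.

*Lower bound.* Suppose that $a=\int u_i(0)\,dx\ne0$ for some $i$. Let $\phi(x)=(1-|x-\lambda_iT|/(A\ell))_+$. At time $T$,
$$\int\phi\,U_i=\int\phi\,\bar u_i-\int\phi'V_i.$$
As $A\to\infty$, the first term on the right tends to $a$, uniformly in $\ell\ge1$. By (8.16), the second is $O(A^{-1/2})$. For a fixed large $A$, we get $|a|/2\le(A\ell)^{1/2}\|U_i(T)\|$. Hence $\|U(T)\|^2\ge cT^{-1/2}$.

Both $H(T)$ and $\|\langle v\rangle^4h(T)\|_{L^2_{x,v}}^2$ are at least $c\|U(T)\|^2$. This completes the proof of Theorem 3. ∎
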